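\documentclass[11pt,reqno,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\uU}{\underline U}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Exact controllability of water waves\\ without surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent\textbf{Abstract.}
We prove that the periodic gravity water wave equations with zero surface tension, in any dimension and in finite or infinite depth, are exactly controllable near rest, in large time, by a pressure acting on an arbitrary open part of the surface. The controlled solution stays small and satisfies the Taylor sign condition. The corresponding statement for the equations linearized at rest is false in every time. The proof has three ingredients: $(i)$ a small wave whose Stokes drift carries every surface particle through the control region; $(ii)$ a normal form, which bounds the linearized flow during the drift; $(iii)$ the Nash-Moser-H\"ormander theorem of Baldi and Haus, with its explicit constants. As an application we show that, if finitely many pressure impulses are allowed, any two smooth states, however large, can be joined exactly in a time independent of them.
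\emph{MSC2020:} 76B15, 93B05, 35Q93, 47J07.
\end{small}

\medskip

\emph{Contents.}
\ref{sec:intro} Introduction ---
\ref{sec:main} A controllability theorem for gravity waves ---
\ref{sec:proof} Proof of Theorem \ref{thm:1} ---
\ref{sec:appl} Application to waves of arbitrary size.

\section{Introduction}\label{sec:intro}

The main result of this paper (Theorem \ref{thm:1}) is that periodic water waves \emph{without surface tension} are exactly controllable, near the rest state, by a pressure applied on an arbitrarily small part of the free surface. If finitely many pressure impulses are also allowed, the restriction on the size of the waves disappears (Theorem \ref{thm:2}).

The closest earlier results are those of Alazard, Baldi and Han-Kwan \cite{ABH} for two-dimensional fluids, and of Zhu \cite{Zhu} in higher dimension under the geometric control condition. They give exact controllability of small gravity-capillary waves in any positive time. Haus and Pasquali \cite{HP} have recently included bottom topography and constant vorticity, and Wan and Yang \cite{WY} have treated hydroelastic waves. In all these works, surface tension or elasticity makes the group velocity grow with the frequency, so that short waves reach the control region quickly.

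For pure gravity waves the group velocity tends to zero at high frequency. Short waves stay where they are, and the system linearized at rest is not exactly controllable in any time (Remark \ref{rem:lin}). There is a second difficulty: a pressure that is too strong reverses the sign of the Taylor coefficient, on which the Cauchy theory rests. The control literature on gravity waves concerns linear models, from Reid and Russell \cite{RR} to \cite{FLLP}, and observability and decay estimates for nonlinear solutions obeying a priori bounds, due to Alazard \cite{A1,A2}. We know of no previous exact controllability theorem for the nonlinear equations.

\medskip

Controllability must therefore come from the nonlinear terms. Very short waves are carried by the fluid particles, and Stokes \cite{St} observed that a travelling wave of amplitude $\e$ makes the particles drift with speed of order $\e^2$. We create such a wave slowly, let it sweep the whole surface through the control region in time $\e^{-2}$, and remove it. During the sweep the linearized system can be controlled up to an error which is smoother than the data. That error is then reduced during a long wait at rest. The cost of the whole operation is a power of $1/\e$, while the sweeping wave solves the equations up to $O(\e^\infty)$.

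What remains is an implicit function problem with loss of derivatives and with polynomially large constants. The theorem of Baldi and Haus \cite{BH}, built on H\"ormander's scheme \cite{Ho}, fits it well: its radius of solvability is explicit in those constants, and smallness is needed in one norm only. Its use for capillary waves is suggested at the end of \cite{BH}.

Linearizing along a nontrivial loop is Coron's return method, used by him for the Euler equations and for a shallow water tank \cite{C1,C2}, and combined with a Nash-Moser scheme by Beauchard \cite{Be}. For linear equations with non-propagating modes it is known that a moving control region helps, see Martin, Rosier and Rouchon \cite{MRR}; here the region is fixed and the fluid moves. The correction of high order approximate solutions by Nash-Moser iteration appears in Texier and Zumbrun \cite{TZ}. Our linear analysis follows Lannes \cite{La} and Alazard, Burq and Zuily \cite{ABZ}, and it uses the absence of three-wave resonances as in \cite{AD,HIT}. In Section \ref{sec:appl} we generate new directions from a quadratic term, in the manner of Agrachev and Sarychev \cite{AS}, and use a Runge-type duality argument like that of \cite{GSU}.

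\medskip

Section \ref{sec:main} contains the statement of Theorem \ref{thm:1} and some comments, and Section \ref{sec:proof} its proof. Large waves are treated in Section \ref{sec:appl}.

\section{A controllability theorem for gravity waves}\label{sec:main}

Let $d\ge1$, $\T^d=(\R/2\pi\Z)^d$, $g>0$ and $h\in(0,\infty]$. The physical cases are $d=1,2$. The fluid fills $\{(x,z):x\in\T^d,\ -h<z<\eta(t,x)\}$. Its velocity is the gradient of a harmonic function $\phi$, with $\pa_z\phi=0$ at $z=-h$ (or $\nabla_{x,z}\phi\to0$ as $z\to-\infty$ if $h=\infty$). Let $\psi$ be the trace of $\phi$ on the surface, and set
\begin{gather*}
G(\eta)\psi=(\pa_z\phi-\nabla\eta\cdot\nabla\phi)|_{z=\eta},\qquad J=\sqrt{1+|\nabla\eta|^2},\\
B=J^{-2}\big(G(\eta)\psi+\nabla\eta\cdot\nabla\psi\big),\qquad V=\nabla\psi-B\nabla\eta,\qquad
Q(\eta,\psi)=\tfrac12J^2B^2-\tfrac12|\nabla\psi|^2 .
\end{gather*}
Thus $(V,B)$ is the velocity at the surface. The mean of $\eta$ is conserved, and $\psi$ matters only up to constants. We write $\langle f\rangle$ for the mean of $f$ and $\Pi f=f-\langle f\rangle$. A \emph{state} is a pair $U=(\eta,\psi)$ of real functions of zero mean with $\eta>-h$. Under an exterior pressure $P(t,x)$ the equations are
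\begin{equation}\label{ww}
\pa_tU=F(U)-(0,\Pi P),\qquad F(U):=\big(G(\eta)\psi,\ -g\eta+\Pi Q(\eta,\psi)\big).
\end{equation}
The \emph{Taylor coefficient} of a path of states is
\begin{equation}\label{taylor}
a:=g+\pa_tB+V\cdot\nabla B,
\end{equation}
and the Taylor sign condition is $a>0$. We denote by $\|\ \|_s$ the norm of $H^s(\T^d)$, both for functions and for pairs.

\begin{theorem}\label{thm:1}
There is $s_*$, depending only on $d$, with the following property. Let $\omega\subset\T^d$ be a nonempty open set and let $\varrho>0$. Then there exist $T_*,\delta>0$ such that, for all $T\ge T_*$ and all states $U_{in},U_{end}$ with
\[
\|U_{in}\|_{s_*+\frac12}+\|U_{end}\|_{s_*+\frac12}\le\delta,
\]
there is a pressure $P\in C([0,T],H^{s_*})\cap C^1([0,T],H^{s_*-1})$, compactly supported in $(0,T)\times\omega$, for which \eqref{ww} has a unique solution $U\in C([0,T],H^{s_*})$ with $U(0)=U_{in}$, and
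\[
U(T)=U_{end}.
\]
At all times $a\ge g/2$ and $\|U(t)\|_{s_*}+\|P(t)\|_{s_*}\le\varrho$.

Moreover, for every $s>s_*$ such that $U_{in},U_{end}\in H^{s+\frac12}$, the same $U$ and $P$ belong to $C([0,T],H^s)\cap C^1([0,T],H^{s-1})$.
\end{theorem}

\subsection{Comments}

\begin{remark}\label{rem:lin}
Let $G_0=G(0)=|D|\tanh(h|D|)$ and $\Omega(\xi)=\sqrt{g|\xi|\tanh(h|\xi|)}$, with $\tanh(h|\xi|)=1$ if $h=\infty$. In the unknown $u=\sqrt g\,\eta+iG_0^{1/2}\psi$, the linearization of \eqref{ww} at rest is
\begin{equation}\label{rest}
\pa_tu+i\Omega(D)u=-iG_0^{1/2}P .
\end{equation}
The symbol $e^{-it\Omega(\xi)}$ is of class $S^0_{1/2,0}$, so the flow is pseudolocal. A singularity outside $\overline\omega$ can therefore be neither created nor removed, whatever $T$ is. Hence Theorem \ref{thm:1} is false for \eqref{rest} as soon as $\overline\omega\ne\T^d$.
\end{remark}

\begin{remark}
No geometric condition is imposed on $\omega$, and $T_*,\delta$ do not depend on $s$. The half derivative between data and solution is already present in the free flow of \eqref{rest}, which preserves $H^s\times H^{s+\frac12}$ and not $H^s\times H^s$. The time $T_*$ given by the proof is large, and we do not determine the minimal one.
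\end{remark}

\section{Proof of Theorem \ref{thm:1}}\label{sec:proof}

For functions of $t$ in a compact interval $I$ we set
\[
|W|_s=\sum_{l=0}^2\sup_I\|\pa_t^lW\|_{s-l},\qquad |f|'_s=\sum_{l=0}^1\sup_I\|\pa_t^lf\|_{s-l}.
\]
We let $X^s$ be the space of real pairs of zero mean in $H^s\times H^{s+\frac12}$. The letter $\mu$ denotes a large integer depending only on $d$, which is increased finitely many times along the proof.

\medskip\noindent
\textbf{The implicit function theorem.}
Our scales $E_\ell,F_\ell$, $\ell\ge0$, are finite $\ell^2$-products of spaces with norms $\|\ \|_{\ell+c}$, $|\ |_{\ell+c}$ or $|\ |'_{\ell+c}$, the time derivatives involved being continuous. The smoothing operators are the Fourier truncations to $|k|\le2^j$, and $R_j$ are the corresponding dyadic projections. On $F_\ell$ we replace the norm by $(\sum_j\|R_jy\|_\ell^2)^{1/2}$. This changes nothing on time-independent components; on the others the new norm lies, up to constants, between the old norms of index $\ell$ and $\ell+1$. The assumptions of \cite{BH} on the scales then hold with absolute constants, and the orthogonality assumption on the datum holds with $A=A_c=1$. Theorem 2.1 of \cite{BH}, with its parameters $(a_0,\mu,a_1,\alpha,\beta,a_2)$ equal to $(m,m,m,3m,3m,6m)$, gives the following statement.

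\begin{theorem}[Baldi-Haus]\label{NM}
Let $m>0$, let $\Lambda:[0,\infty)\to[1,\infty)$ be increasing, and let $\mc V=\{v\in E_m:\|v\|_m<1/\Lambda(0)\}$. Suppose that $\Phi:\mc V\cap E_{\ell+m}\to F_\ell$ is $C^2$ for all $\ell\ge0$, with
\begin{equation}\label{NM1}
\|\Phi''(v)[w,w']\|_\ell\le\Lambda(\ell)\big(\|w\|_{\ell+m}\|w'\|_m+\|w\|_m\|w'\|_{\ell+m}+\|v\|_{\ell+m}\|w\|_m\|w'\|_m\big).
\end{equation}
Suppose that, for $v\in\mc V\cap E_\infty$, $\Phi'(v)$ has a right inverse $\Psi(v):F_\infty\to E_\infty$ with
\begin{equation}\label{NM2}
\|\Psi(v)y\|_\ell\le\Lambda(\ell)\big(\|y\|_\ell+\|v\|_{\ell+m}\|y\|_0\big)\qquad\forall\ell\ge m .
\end{equation}
If $\|y\|_{3m}\le c\Lambda(6m)^{-3}$, there is $v\in\mc V$ with $\Phi(v)=\Phi(0)+y$, and
\[
\|v\|_\ell\le C_\ell\,\Lambda(\ell+3m)^{n_\ell}\|y\|_\ell
\]
for every $\ell\ge3m$ such that $y\in F_\ell$. Here $c>0$ depends only on $m$, and $C_\ell,n_\ell$ only on $m,\ell$.
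\end{theorem}

\noindent
\textbf{Paradifferential and Dirichlet-Neumann operators.}
Fix a radial $\varsigma\in C_c^\infty(\{|\xi|<1/4\})$ equal to $1$ near $0$. For a symbol $p(x,\xi)$ put
\[
\widehat{T_pf}(k')=\sum_{k\ne0}\varsigma\Big(\frac{k'-k}{|k|}\Big)\hat p(k'-k,k)\hat f(k).
\]
Then $T_pf$ has zero mean, $T_{p(\xi)}=p(D)\Pi$, and $T_p$ preserves real functions if $p$ is real and even in $\xi$. We use the basic calculus \cite{Me}. If $p,p'$ have orders $n,n'$, then $T_p$, $T_p^*-T_{\bar p}$ and $T_pT_{p'}-T_{pp'}$ have orders $n$, $n-1$ and $n+n'-1$, with norms bounded linearly or bilinearly by $W^{1,\infty}_x$ seminorms of the symbols. Also $\|(c-T_c)f\|_s\le C_s\|c\|_{s+d}\|f\|_0$ for a function $c(x)$ and $s\ge0$. Let
\[
\lambda=\tanh(h|\xi|)\sqrt{J^2|\xi|^2-(\nabla\eta\cdot\xi)^2},\qquad R(\eta)=G(\eta)-T_\lambda ,
\]
so that $R(0)=0$. We use the following standard facts; see \cite[Section 3]{La}, \cite{Lb,AM} for (G1)--(G3) and \cite[Chapter 7]{Ta} for (G4). There is an integer $\sigma\ge d+3$, depending only on $d$, for which they hold with constants uniform for $\|U\|_\sigma\le K$, $\eta+h\ge1/K$.

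\begin{itemize}
\item[(G1)] Each of the maps $\mc G(U)=G(\eta)\psi,\ B,\ V,\ F(U)$ is smooth from $H^{s+\sigma}$ to $H^s$, $s\ge0$, and for $j\ge0$
\[
\|d^j\mc G(U)[W_1,\dots,W_j]\|_s\le C_{s,j}\Big((1+\|U\|_{s+\sigma})\prod_i\|W_i\|_\sigma+\sum_i\|W_i\|_{s+\sigma}\prod_{i'\ne i}\|W_{i'}\|_\sigma\Big).
\]
\item[(G2)] The derivative of $G(\eta)\psi$ with respect to $\eta$ in the direction $\zeta$ is $-G(\eta)(B\zeta)-\dv(V\zeta)$.
\item[(G3)] $\|R(\eta)f\|_s\le C_s(\|f\|_s+\|\eta\|_{s+\sigma}\|f\|_\sigma)$ for $s\ge\sigma$.
\item[(G4)] For smooth $\eta$, $G(\eta)$ is a symmetric pseudodifferential operator, invertible on smooth functions of zero mean. If $\eta$ depends smoothly on parameters, so do $G(\eta)$, its inverse, and the pseudodifferential operator of order zero $R(\eta)$.
\end{itemize}

\noindent
\textbf{The linearized system.}
Let $\uU=(\eta,\psi)\in C^2(I,C^\infty)$ be a path of states, not necessarily a solution, with coefficients $B,V,a$. For $W=(\zeta,\dot\psi)$ introduce the good unknown
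\[
Z=(\zeta,\ph)=\mc MW:=\big(\zeta,\Pi(\dot\psi-B\zeta)\big).
\]
By (G2), the first component of $F'(\uU)W$ is $F_1'=G(\eta)\ph-\dv(V\zeta)$, and the derivative of $Q$ is $BF_1'-V\cdot\nabla\ph-(V\cdot\nabla B)\zeta$. Hence $\pa_tW=F'(\uU)W+\tilde f$ is equivalent to
\begin{equation}\label{lin}
\pa_tZ=\mc AZ+f,\qquad \mc AZ:=\big(G(\eta)\ph-\dv(V\zeta),\ -\Pi(a\zeta+V\cdot\nabla\ph)\big),
\end{equation}
where $f=\mc M\tilde f$. Note that $\mc M(0,\Pi P)=(0,\Pi P)$. Assume that
\begin{equation}\label{K}
|\uU|_{2\mu}\le K,\qquad a\ge1/K,\qquad\eta+h\ge1/K,\qquad 0\le g\le K .
\end{equation}
(The case $g=0$ will be needed in Section \ref{sec:appl}.) Put $\gamma=\sqrt{a\lambda}$, $\mathsf D=\pa_t+T_V\cdot\nabla$, and
\[
u=\mc TZ:=T_{\sqrt a}\zeta+iT_{\sqrt\lambda}\ph .
\]
Then \eqref{lin} gives
\begin{equation}\label{sym}
\mathsf Du+iT_\gamma u=\mc R[\uU]Z+\mc Tf,
\end{equation}
where
\begin{align*}
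\mc R[\uU]Z={}&[\mathsf D,T_{\sqrt a}]\zeta+i[\mathsf D,T_{\sqrt\lambda}]\ph+(T_{\sqrt a}T_\lambda-T_\gamma T_{\sqrt\lambda})\ph-i(T_{\sqrt\lambda}T_a-T_\gamma T_{\sqrt a})\zeta\\
&+\mc T\Big(R(\eta)\ph+T_V\cdot\nabla\zeta-\dv(V\zeta),\ \Pi\big((T_a-a)\zeta+(T_V-V)\cdot\nabla\ph\big)\Big).
\end{align*}
We have $\mc R[0]=0$. By the calculus, (G1) and (G3),
\[
\|\mc R[\uU]Z\|_s\le C_s\big(\|Z\|_{X^s}+|\uU|_{s+\mu}\|Z\|_{X^\sigma}\big),\qquad s\ge\sigma.
\]
By ellipticity the energy
\begin{equation}\label{energy}
\mc E_s:=\big(\|T_{\sqrt a}\zeta\|_s^2+\|T_{\sqrt\lambda}\ph\|_s^2+\|\zeta\|_0^2+\|\ph\|_0^2\big)^{1/2}
\end{equation}
is equivalent to $\|Z\|_{X^s}$. Its first two terms add up to $\|u\|_s^2$, and the symbol $V\cdot\xi+\gamma$ is real and of order one. Therefore
\begin{equation}\label{dE}
\Big|\frac d{dt}\mc E_s\Big|\le C_s\big(\mc E_s+|\uU|_{s+\mu}\mc E_\sigma+\|f\|_{X^s}\big),\qquad s\ge\sigma .
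\end{equation}
As in \cite{La}, a parabolic regularization now shows that \eqref{lin} is uniquely solvable in $C^\infty$, forward and backward in time. We call $\mc S(t,t')$ its propagator. Gronwall's lemma, applied first with $s=\sigma$, gives for any $t_0\in I$
\begin{equation}\label{tame}
\sup_I\|Z\|_{X^s}\le C_{s,K,|I|}\big(D_s+|\uU|_{s+\mu}D_\sigma\big),\qquad D_s:=\|Z(t_0)\|_{X^s}+\int_I\|f\|_{X^s}\,dt .
\end{equation}
By (G2) and (G3), $\mc A$ and $\pa_t\mc A$ lose at most one and two derivatives, with tame bounds. So the time derivatives can be read off the equation: for $s\ge s_0:=\sigma+2$,
\begin{equation}\label{time}
|Z|_s+|W|_s\le C_s\big(M_s+|\uU|_{s+\mu}M_{s_0}\big),\qquad M_s:=\sup_I\|Z\|_{X^s}+|f|_s' .
\end{equation}

\noindent
\textbf{The sweeping wave.}
Fix $\chi\in C_c^\infty(\omega)$, $\chi\ge0$, $\chi\not\equiv0$. For $\nu\ge0$ let $\mc H_\nu$ be the span of the $e^{ik\cdot x}$ with $k\ne0$, $\Omega(k)=\nu$, and let $\pi_\nu$ be the orthogonal projection onto it. The nonzero $\mc H_\nu$ are eigenspaces of the Laplacian. By a theorem of Connes \cite{Cn} (see also \cite{Ko}), $\int\chi|p|^2\ge c\|p\|_0^2$ for all Laplace eigenfunctions $p$ on $\T^d$, with $c>0$ independent of the eigenvalue. Hence
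\begin{equation}\label{obs}
p\mapsto\pi_\nu(\chi p)\ \text{ is invertible on }\mc H_\nu,\text{ with inverse bounded uniformly in }\nu .
\end{equation}
As a function of $|\xi|$, $\Omega$ is increasing and $\Omega/|\xi|$ is strictly decreasing, so $\Omega$ is strictly subadditive. Let $e_1,\dots,e_d$ be the standard basis and $\varpi=\Omega(e_1)$. Then
\begin{equation}\label{nonres}
|\Omega(k\pm e_j)-\Omega(k)|<\varpi,\qquad\Omega(k\pm e_j)+\Omega(k)\ge2\varpi\qquad\text{if }k,\ k\pm e_j\in\Z^d\setminus\{0\}.
\end{equation}

Let $c_*=\frac12(\varpi+g^2\varpi^{-3})$. Choose real $\alpha_1,\dots,\alpha_d\in C_c^\infty(0,1)$ with disjoint supports such that
\begin{equation}\label{stair}
3c_0:=\min_{x\in\T^d}\int_0^1\chi(x+\Gamma(\tau))\,d\tau>0,\qquad\Gamma(\tau):=c_*\sum_je_j\int_0^\tau\alpha_j^2 .
\end{equation}
This is possible because a staircase path, with positive steps along the axes, can visit any given finite subset of $\T^d$. With $\vartheta_j=x_j-\varpi t$, set
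\[
U_1(\tau,t,x)=\sum_j\alpha_j(\tau)\Big(\cos\vartheta_j,\ \frac g\varpi\sin\vartheta_j\Big).
\]

\begin{lemma}\label{lem:ref}
There are smooth functions $\bar U,\bar P$ of $(\e,\tau,t,x)$, periodic in $t$ and vanishing for $\tau$ outside a compact subset of $(0,1)$, with $\bar P=0$ for $x\notin\supp\chi$, such that the following holds. We have
\[
\bar U=\e U_1+\e^2U_2+O(\e^3),\qquad \bar P=O(\e^3),
\]
where $U_2$ is a linear combination of the functions $\alpha_j^2e^{\pm2i\vartheta_j}$. After the substitution $\tau=\e^2t$, the residual
\[
\bar f:=\pa_t\bar U-F(\bar U)+(0,\Pi\bar P)
\]
is $O(\e^n)$ for every $n$, together with all its derivatives, uniformly in $t$.
\end{lemma}

\begin{proof}
We look for formal series $\sum\e^nU_n$ and $\sum\e^nP_n$ whose coefficients are trigonometric polynomials in $\varpi t$. Let $\mc A_0=F'(0)$. Then $\pa_tU_1=\mc A_0U_1$, and at order $n\ge2$ we need
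\[
(\pa_t-\mc A_0)U_n+(0,\Pi P_n)=f_n,
\]
where $f_n$ is the sum of $-\pa_\tau U_{n-2}$ (with $U_0=0$) and of multilinear expressions in $U_1,\dots,U_{n-1}$. For one harmonic $e^{i\nu t}(f',f'')$ of $f_n$, with unknown $e^{i\nu t}(\zeta,\ph)$ and pressure $e^{i\nu t}P$, this is equivalent to
\[
(\Omega(D)^2-\nu^2)\zeta=i\nu f'+G_0(f''-\Pi P),\qquad\ph=G_0^{-1}(i\nu\zeta-f').
\]
By \eqref{obs} there is a unique $P\in\chi\mc H_{|\nu|}$ making the right side of the first equation orthogonal to $\mc H_{|\nu|}$. There is then a unique solution $\zeta\perp\mc H_{|\nu|}$ of zero mean. It is smooth, because $\Omega(k)\to\infty$. This procedure is linear, respects reality and does not enlarge supports in $\tau$.

Since $\alpha_i\alpha_j=0$ for $i\ne j$, the term $f_2$ contains only the harmonics $\alpha_j^2e^{\pm2i\vartheta_j}$. As $\Omega(2e_j)<2\varpi$, we get $P_2=0$ and the stated form of $U_2$. Borel's lemma in $\e$ concludes the proof.
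\end{proof}

From now on $\tau=\e^2t$, the parameter $\e$ is small, and
\begin{equation}\label{param}
T_1=\e^{-2},\qquad N=\e^{-6},\qquad T=N^3,\qquad I=[0,T].
\end{equation}
Thus $\bar U=0$ near $t=0$ and for $t\ge T_1$. We linearize at
\begin{equation}\label{v}
\uU=\bar U+v,\qquad v\in C^2(I,C^\infty),\quad|v|_{2\mu}\le T^{-2\sigma-1}.
\end{equation}
Then \eqref{K} holds with a fixed $K$. Constants are independent of $\e$ and $v$.

\medskip\noindent
\textbf{Long time estimate.}
The size $\e$ of the coefficients would allow a growth $e^{C/\e}$ during the sweep, which the residual $O(\e^\infty)$ could not compensate. In fact there is no growth.

\begin{proposition}\label{prop:long}
Under \eqref{v}, the solutions of \eqref{lin} satisfy
\begin{equation}\label{long}
\sup_I\|Z\|_{X^s}\le C_s\big(D_s+T|v|_{s+\mu}D_\sigma\big),\qquad s\ge\sigma .
\end{equation}
The same bound, with $H^s$ in place of $X^s$, holds for the scalar equation $\pa_tr+V\cdot\nabla r=f$.
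\end{proposition}

\begin{proof}
Fix $s$. We may assume that $\e$ is smaller than a constant $\e_s$, because for $\e\ge\e_s$ the time $T$ is bounded and \eqref{tame} applies.

$\bullet$ \emph{The contribution of $v$.} We claim that
\begin{equation}\label{Rdiff}
\|(\mc R[\uU]-\mc R[\bar U])Z\|_s\le C_s\big(T^{-1}\|Z\|_{X^s}+|v|_{s+\mu}\|Z\|_{X^\sigma}\big).
\end{equation}
Apart from $R(\eta)\ph$, the terms of $\mc R$ are sums of bounded multilinear expressions in the symbols and coefficients, and for them \eqref{Rdiff} follows from (G1). For the remaining term split $\ph=\ph_\flat+\ph_\sharp$ into frequencies $\le T^2$ and $>T^2$. By (G3),
\[
\|R(\eta)\ph_\sharp\|_s+\|R(\bar\eta)\ph_\sharp\|_s\le C_s\big(T^{-1}\|\ph\|_{s+\frac12}+|v|_{s+\sigma}\|\ph\|_\sigma\big).
\]
By (G1) and linearity in $\ph_\flat$,
\[
\|(R(\eta)-R(\bar\eta))\ph_\flat\|_s\le C_s\big(|v|_\sigma T^{2\sigma}\|\ph\|_s+|v|_{s+\sigma}\|\ph\|_\sigma\big).
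\]
In view of \eqref{v}, this proves \eqref{Rdiff}.

$\bullet$ \emph{Expansion in $\e$.} Let $w=|D|^su$. Let $\mathsf p=V\cdot\xi+\gamma-\Omega(\xi)$, a real symbol of order one with seminorms $O(\e)$, and let $\mc P$ be the skew-adjoint part of $iT_{\mathsf p}$. By \eqref{sym},
\[
(\pa_t+i\Omega(D)+\mc P)w=\big(\mc P-|D|^s\,iT_{\mathsf p}|D|^{-s}\big)w+|D|^s\big(\mc R[\uU]Z+\mc Tf\big).
\]
The first operator on the right has order zero and is linear in $\mathsf p$. On the right side we replace $\uU$ by $\bar U$, using \eqref{Rdiff}. By (G4) the resulting operators are smooth families of pseudodifferential operators in $(\e,\tau,t)$, which vanish for $\e=0$ and for $\tau\ge1$. We expand them to first order in $\e$. We also use $Z=\mc T_0^{-1}u+O(\e\|Z\|_{X^s})$ in $X^s$, where $\mc T_0$ is the value of $\mc T$ at rest; in particular $\|w\|_0\simeq\|Z\|_{X^s}$. The result is
\begin{equation}\label{w}
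(\pa_t+i\Omega(D)+\mc P)w=\e\mc Nw+\mathsf e,\qquad
\|\mathsf e\|_0\le C_s\big(\mathfrak m(t)\|w\|_0+|v|_{s+\mu}\|Z\|_{X^\sigma}+\|f\|_{X^s}\big),
\end{equation}
where $\mathfrak m=\e^2\mathbf 1_{[0,T_1]}+T^{-1}$, so that $\int_I\mathfrak m\le2$.

The operator $\mc N$ is pseudodifferential of order zero in $(w,\bar w)$. It depends linearly on $U_1$ and its $t$-derivatives, and the construction commutes with translations in $x$. Therefore
\[
\mc Nw=\sum_{j,\pm}\alpha_j(\tau)e^{\pm i\vartheta_j}\big(n_{j\pm}(D)w+n'_{j\pm}(D)\bar w\big)
\]
with symbols $n_{j\pm},n'_{j\pm}$ of order zero. All functions have zero mean, so only frequencies $k$ with $k\ne0$ and $k\pm e_j\ne0$ occur.

$\bullet$ \emph{Normal form.} Define $\mc B$ by the same formula as $\mc N$, with the symbols
\[
b_{j\pm}(k)=\frac{-i\,n_{j\pm}(k)}{\Omega(k\pm e_j)-\Omega(k)\mp\varpi},\qquad
b'_{j\pm}(k)=\frac{-i\,n'_{j\pm}(k)}{\Omega(k\pm e_j)+\Omega(k)\mp\varpi}
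\]
at those frequencies, and zero at the others. The denominators do not vanish, by \eqref{nonres}. As $|k|\to\infty$ the first tends to $\mp\varpi$ and the second grows like $|k|^{1/2}$. So $b_{j\pm}$ has order $0$ and $b'_{j\pm}$ has order $-\frac12$. By construction $[\pa_t+i\Omega(D),\mc B]=\mc N+O(\e^2)$ in $\mc L(L^2)$, the error coming from the derivative of $\alpha_j(\e^2t)$.

We also have $[\mc P,\mc B]=O(\e)$ in $\mc L(L^2)$. For the part of $\mc B$ acting on $w$, this is a commutator of scalar operators of orders $1$ and $0$. For the part acting on $\bar w$, write $\mc P$ as $T_V\cdot\nabla$, which commutes with complex conjugation and so again gives a true commutator, plus an operator of order $\frac12$, which is compensated by the order of $b'_{j\pm}$.

Since $\mc B=0$ for $t\ge T_1$, the function $\tilde w=w-\e\mc Bw$ solves $(\pa_t+i\Omega(D)+\mc P)\tilde w=\tilde{\mathsf e}$, where $\tilde{\mathsf e}$ obeys the bound in \eqref{w}. The operator $i\Omega(D)+\mc P$ is skew-adjoint and $\|\tilde w\|_0\simeq\|w\|_0$. Gronwall's lemma gives \eqref{long}, first for $s=\sigma$, where $|v|_{\sigma+\mu}\le T^{-1}$, and then for all $s$.

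For the scalar equation, repeat the proof with $u=\Pi r$ and with $\gamma,\Omega$ replaced by $0$; the denominators are then $\mp\varpi$. The mean of $r$ is bounded by integrating along characteristics.
\end{proof}

\noindent
\textbf{Stokes drift.}
Let $x(t)$ solve $\dot x=V(t,x)$ on $[0,T_1]$. By Lemma \ref{lem:ref}, $B=\e\varpi\sum\alpha_j\sin\vartheta_j+O(\e^2)$, and the $j$-th component of $V$ is
\[
V_j=\e\frac g\varpi\alpha_j\cos\vartheta_j+\e^2\big(\pa_j\psi_2+\varpi\alpha_j^2\sin^2\vartheta_j\big)+O(\e^3).
\]
Along the trajectory $\dot\vartheta_j=V_j-\varpi$, hence
\[
\frac d{dt}\Big(x_j+\e\frac g{\varpi^2}\alpha_j\sin\vartheta_j\Big)
=\e^2\Big(\pa_j\psi_2+\varpi\alpha_j^2\sin^2\vartheta_j+\frac{g^2}{\varpi^3}\alpha_j^2\cos^2\vartheta_j\Big)+O(\e^3).
\]
The bracket on the right is $c_*\alpha_j^2$ plus multiples of $\alpha_j^2e^{\pm2i\vartheta_j}$. Since $\dot\vartheta_j=-\varpi+O(\e)$, these last terms are time derivatives of bounded functions, up to $O(\e)$. Integrating,
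\begin{equation}\label{drift}
x(t)=x(0)+\Gamma(\e^2t)+O(\e),\qquad0\le t\le T_1 .
\end{equation}
Let $D_t=\pa_t+V\cdot\nabla$, and let $r$ solve $D_tr=\e^2\chi$, $r(0)=0$, on $[0,T_1]$. By \eqref{stair} and \eqref{drift}, $r(T_1,\cdot)\ge2c_0$ for small $\e$. Choose a smooth $\Theta$, equal to $1$ on $(-\infty,c_0/2]$ and to $0$ on $[c_0,\infty)$, and set
\[
\rho=\Theta(r),\qquad\dot\rho:=D_t\rho=\e^2\chi\,\Theta'(r).
\]
Then $\rho=1$ for $t\le1$, $\rho=0$ near $t=T_1$, and $\dot\rho$ vanishes outside $\supp\chi$. Proposition \ref{prop:long}, the equation for $r$ and Moser's composition estimate give
\begin{equation}\label{rho}
|\rho|_s+|\dot\rho|_s\le C_s(1+T|v|_{s+\mu}).
\end{equation}

\noindent
\textbf{Control of the linearized system.}

\begin{proposition}\label{prop:control}
Let $\e$ be small and assume \eqref{v}. For all smooth $Z_0,Z_T$ and all $f\in C^1(I,C^\infty)$, of zero mean, there is $P\in C^1(I,C^\infty)$, depending linearly on them and supported in $[1,T-1]\times\supp\chi$, such that the solution of
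\begin{equation}\label{lincontrol}
\pa_tZ=\mc AZ+f-(0,\Pi P),\qquad Z(0)=Z_0,
\end{equation}
satisfies $Z(T)=Z_T$. With $\mc D_s=\|Z_0\|_{X^s}+\|Z_T\|_{X^s}+\sup_I\|f\|_{X^s}$, we have
\begin{equation}\label{cost}
\sup_I\|Z\|_{X^s}+|P|'_s\le C_s\e^{-n_s}\big(\mc D_s+|v|_{s+\mu}\mc D_{s_0}\big),\qquad s\ge s_0,
\end{equation}
for some exponents $n_s$ independent of $\e$.
\end{proposition}

\begin{proof}
We first take $f=0$ and a smooth initial datum $Y$, and construct a pressure $\mc CY$ which almost brings it to zero. Write $[Y]_s=\|Y\|_{X^s}+T|v|_{s+\mu}\|Y\|_{X^\sigma}$.

$\bullet$ \emph{The sweep, $0\le t\le T_1$.} Let $(\zeta,\ph)=\mc S(t,0)Y$ and put
\[
\tilde Z=\Big(\Pi(\rho\zeta),\ \Pi\big(\rho\ph+\dot\rho\,T_{1/\lambda}\zeta\big)\Big),\qquad
P=-\dot\rho\,\ph-D_t\big(\dot\rho\,T_{1/\lambda}\zeta\big).
\]
Then $\tilde Z(0)=Y$, $\tilde Z(T_1)=0$, and $P$ is real and supported in $[1,T_1)\times\supp\chi$. With $G=G(\eta)$, a direct computation gives $\pa_t\tilde Z=\mc A\tilde Z-(0,\Pi P)+(\mathsf e_1,\mathsf e_2)$, where
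\begin{align*}
\mathsf e_1&=\Pi\big(\dot\rho\zeta-G(\dot\rho\,T_{1/\lambda}\zeta)-[G,\rho]\ph\big)-\langle\rho\zeta\rangle\dv V,\\
\mathsf e_2&=\langle a\zeta+V\cdot\nabla\ph\rangle\,\Pi\rho-\langle\rho\zeta\rangle\,\Pi a .
\end{align*}
By (G3), the operator $[G,\rho]$ has order $0$, and it acts on $\ph\in H^{s+\frac12}$. The operator $\dot\rho-G\dot\rho\,T_{1/\lambda}$ has order $-1$. The other terms are numbers, bounded by $C\|Y\|_{X^\sigma}$, times coefficients. So \eqref{long} and \eqref{rho} give $\|(\mathsf e_1,\mathsf e_2)\|_{X^{s+1/2}}\le C_s[Y]_s$. The solution of \eqref{lincontrol} with datum $Y$ and this pressure takes at time $T_1$ the value
\begin{equation}\label{Z1}
Z^1=-\int_0^{T_1}\mc S(T_1,t)(\mathsf e_1,\mathsf e_2)\,dt,\qquad\|Z^1\|_{X^{s+1/2}}\le C_s\e^{-2}[Y]_s\quad(s\ge\sigma).
\end{equation}

$\bullet$ \emph{The wait, $T_1\le t\le T$.} Split $Z^1=Z^1_\flat+Z^1_\sharp$ into frequencies $\le N$ and $>N$, and let $u^1=\mc T_0Z^1_\flat$. There are at most $N^2$ eigenvalues $\nu\le\Omega(Ne_1)$ of $\Omega(D)$ on functions of zero mean. For each of them, \eqref{obs} gives $p_\nu\in\mc H_\nu$ with
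\[
\pi_\nu(\chi p_\nu)=-iG_0^{-1/2}\pi_\nu u^1,\qquad\|p_\nu\|_{s+\frac12}\le C_s\|\pi_\nu u^1\|_s .
\]
Let $L=T-T_1$, $t'=t-T_1$, fix a real $\beta\in C_c^\infty(0,1)$ with $\int\beta=1$, and set
\[
P=\frac2L\,\beta\Big(\frac{t'}L\Big)\,\chi\ \mathrm{Re}\sum_\nu e^{-i\nu t'}p_\nu,\qquad\text{so that}\quad\int_{T_1}^T\|P\|_{s+\frac12}\,dt\le C_s\|u^1\|_s .
\]
Let $u$ solve the constant coefficient equation \eqref{rest} with this pressure and $u(T_1)=u^1$. With $\hat\beta(y)=\int\beta(\theta)e^{-iy\theta}d\theta$, Duhamel's formula reads
\[
e^{iL\Omega(D)}u(T)=u^1-iG_0^{1/2}\sum_{\nu,\nu'}\pi_{\nu'}\Big(\hat\beta\big(L(\nu-\nu')\big)\chi p_\nu+\hat\beta\big(-L(\nu+\nu')\big)\chi\bar p_\nu\Big),
\]
where $\nu'$ runs over all eigenvalues. The terms containing $p_\nu$ with $\nu'=\nu$ cancel $u^1$. In all other terms the argument of $\hat\beta$ has modulus at least $cLN^{-3/2}$. Indeed, distinct values of $|k|\le N+1$ differ by at least $c/N$, and the radial derivative of $\Omega$ is at least $c|\xi|^{-1/2}$ for $|\xi|\ge1$. Using $|\hat\beta(y)|\le C/|y|$, orthogonality in $\nu'$ and the Cauchy-Schwarz inequality in $\nu$, we get
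\[
\|u(T)\|_\sigma\le CN^{3/2}L^{-1}N\|u^1\|_\sigma\le CN^{-1/2}\|u^1\|_\sigma .
\]

We apply the same pressure to \eqref{lincontrol}, where now $\uU=v$. The difference between the solution issued from $Z^1$ and $\mc T_0^{-1}u$ has initial value $Z^1_\sharp$ and source $(\mc A-\mc A_0)\mc T_0^{-1}u$. By (G1), this source is bounded in $X^\sigma$ by $C|v|_{2\mu}\|u\|_{2\sigma}\le C|v|_{2\mu}N^\sigma\|u^1\|_\sigma$. By \eqref{v} and \eqref{long}, the final state is therefore bounded in $X^\sigma$ by $CN^{-1/2}\|Z^1\|_{X^{\sigma+1/2}}$.

$\bullet$ \emph{Exact control.} Let $\mc CY$ be the pressure just defined on $[0,T]$, and write the corresponding final state as $\mc S(T,0)\mc KY$. Since $N^{-1/2}=\e^3$, estimates \eqref{long} and \eqref{Z1} give
\begin{equation}\label{Kest}
\|\mc KY\|_{X^\sigma}\le C\e\|Y\|_{X^\sigma},\qquad\|\mc KY\|_{X^{s+1/2}}\le C_s\e^{-2}[Y]_s\quad(s\ge\sigma).
\end{equation}
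By linearity, $\mc CY$ steers $0$ to $-\mc S(T,0)(1-\mc K)Y$. Hence $P=\mc CY$ solves the problem of the proposition if
\[
(1-\mc K)Y=Y_0:=Z_0-\mc S(0,T)Z_T+\int_0^T\mc S(0,t)f(t)\,dt .
\]
For small $\e$ the first bound in \eqref{Kest} gives a unique solution $Y\in X^\sigma$, with $\|Y\|_{X^\sigma}\le2\|Y_0\|_{X^\sigma}$. The second shows that $Y=Y_0+\mc KY$ is smooth. It also gives $\|Y\|_{X^s}\le\|Y_0\|_{X^s}+C_s\e^{-2}[Y]_{s-1/2}$ for $s\ge s_0$. By interpolation,
\[
C_s\e^{-2}\|Y\|_{X^{s-1/2}}\le\tfrac12\|Y\|_{X^s}+C'_s\e^{-4s}\|Y\|_{X^\sigma},
\]
so $\|Y\|_{X^s}$ is bounded by the right side of \eqref{cost}. The bound for $|P|'_s$ follows from the two formulas for $P$, by \eqref{time}, \eqref{long} and \eqref{rho}. The bound for $Z$ follows from \eqref{long}, applied on $[0,T_1]$ to $Z-\tilde Z$ and on $[T_1,T]$ to $Z$.
\end{proof}

\noindent
\textbf{The nonlinear problem.}
Choose $\tilde\chi\in C_c^\infty((0,T)\times\omega)$, equal to $1$ on $[1,T-1]\times\supp\chi$, with derivatives bounded independently of $\e$. For $s=\ell+s_0$, let $E_\ell$ be the space of pairs $(v,p)$ measured by $|v|_s$ and $|p|'_s$. Let $F_\ell$ be the space of triples $(\tilde f,W_0,W_T)$ measured by $|\tilde f|'_{s+1/2}$, $\|W_0\|_{s+1/2}$, $\|W_T\|_{s+1/2}$, renormed as explained above. All components except $p$ have zero mean. Define
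\[
\Phi(v,p)=\Big(\pa_tv-F(\bar U+v)+F(\bar U)+(0,\Pi(\tilde\chi p)),\ v(0),\ v(T)\Big).
\]
Take $m=2\mu$. Estimate \eqref{NM1} follows from (G1), with constants independent of $\e$. Proposition \ref{prop:control}, conjugated by $\mc M$ and completed by \eqref{time}, gives a right inverse satisfying \eqref{NM2}; note that its pressure satisfies $\tilde\chi P=P$. Thus Theorem \ref{NM} applies with $\Lambda(\ell)$ equal to a constant times a negative power of $\e$, both depending on $\ell$. We take $\Lambda(0)$ so large that $(v,p)\in\mc V$ implies the smallness condition in \eqref{v}.

Let $s_*=3m+s_0$ and $y=(-\bar f,U_{in},U_{end})$. By Lemma \ref{lem:ref}, $\|y\|_{3m}\le C_n\e^n+C\delta$ for every $n$. We fix first $\e$, and then $\delta$, so small that Theorem \ref{NM} gives a solution of $\Phi(v,p)=y$ with $\|(v,p)\|_{3m}\le\e$. Then
\[
U=\bar U+v,\qquad P=\bar P+\tilde\chi p
\]
solve \eqref{ww}, with $U(0)=U_{in}$ and $U(T)=U_{end}$. Moreover $|U|_{s_*}+|P|'_{s_*}\le C\e$, which gives $a\ge g/2$ and the bound by $\varrho$. The higher regularity is part of Theorem \ref{NM}. This proves existence for the time $\e^{-18}$. For any time larger than or equal to $T_*:=2\e^{-18}$, steer $U_{in}$ to $0$, stay at rest, and steer $0$ to $U_{end}$.

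\medskip\noindent
\textbf{Uniqueness.}
Let $U'\in C([0,T],H^{s_*})$ be another solution with the same datum and pressure. Then $W=U'-U$ solves $\pa_tW=F'(U)W+\tilde f$, where by (G1)
\[
\|\tilde f\|_{\sigma+\frac12}\le C\|W\|_{2\sigma+\frac12}\|W\|_\sigma\le C'\|\mc MW\|_{X^\sigma}.
\]
The derivation of \eqref{dE} for $s=\sigma$ uses only finitely many derivatives, and it applies to $\uU=U$ and this $W$. It gives $|\frac d{dt}\mc E_\sigma|\le C\mc E_\sigma$, so $W=0$. The proof of Theorem \ref{thm:1} is finished. \qed

\section{Application to waves of arbitrary size}\label{sec:appl}

A classical way of generating waves is an impulsive pressure $P=q(x)\delta_{t_0}(t)$. By \eqref{ww}, it leaves $\eta$ unchanged and makes $\psi$ jump by $-\Pi q$ at time $t_0$. We call it an \emph{impulse in $\omega$} if $q\in C_c^\infty(\omega)$. A solution with $P=0$ is called \emph{free}.

\begin{theorem}[Global exact controllability]\label{thm:2}
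Let $\omega\subset\T^d$ be a nonempty open set, let $T_*$ be given by Theorem \ref{thm:1}, and let $T>T_*$. For any two smooth states $U_{in},U_{end}$ there is a pressure
\[
P=P_0+\sum_{i=1}^nq_i(x)\delta_{t_i}(t),\qquad q_i\in C_c^\infty(\omega),\quad 0<t_1<\dots<t_n<T,
\]
with $P_0\in C^1([0,T],C^\infty)$ supported in $(0,T)\times\omega$, such that the solution of \eqref{ww} with $U(0)=U_{in}$ exists on $[0,T]$ and satisfies $U(T)=U_{end}$. The solution is smooth in $x$, satisfies the Taylor sign condition between the impulses, and is unique.
\end{theorem}

For smooth states write $U\leadsto_\theta U'$ if $U'$ is a $C^\infty$ limit of states reached from $U$ by finitely many impulses in $\omega$ and free arcs, of total duration at most $\theta$. The main step is the following.

\begin{proposition}\label{prop:approx}
For every smooth state $U$ and every $\theta>0$ we have $U\leadsto_\theta0$.
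\end{proposition}

We need three lemmas. The first is the Cauchy theory of Wu \cite{Wu} and Lannes \cite{La}, with $g$ as a parameter that may vanish.

\begin{lemma}\label{lem:free}
Let $g\ge0$ and let $U_0=(\eta_0,\psi_0)$ be a smooth state, with $g>0$ or $\psi_0\ne0$. Then there is a smooth free solution issued from $U_0$ for a short time, and its Taylor coefficient is positive. A smooth free solution with $a>0$ on a compact interval persists on that interval under small changes of $g\ge0$ and of $U_0\in C^\infty$, and it varies continuously in every norm $|\ |_s$.
\end{lemma}

\begin{proof}
At any time where $\pa_tU=F(U)$ one has $a=-\pa_z\mathsf P$ on the surface. Here the fluid pressure $\mathsf P$ vanishes on the surface and solves $-\Delta_{x,z}\mathsf P=|\nabla^2_{x,z}\phi|^2$, with $\pa_z\mathsf P=-g$ at the bottom or at infinity. It is not identically zero if $g>0$ or $\psi\ne0$. The maximum principle and Hopf's lemma then give $a>0$, as in \cite{Wu}.

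Along any smooth path $\uU$ with $a>0$, Theorem \ref{NM} applies to
\[
\Phi(v)=\big(\pa_tv-F(\uU+v)+F(\uU),\ v(0)\big),
\]
by \eqref{tame} and \eqref{time}, with $\Lambda$ locally uniform in $g\ge0$. Taking for $\uU$ the given solution proves the second assertion. For the first, use Borel's lemma to find $\uU$ with $\uU(0)=U_0$ whose residual $f=\pa_t\uU-F(\uU)$ is flat at $t=0$. Then $a>0$ on a short interval. Multiplying $f$ by a cutoff at a small time scale $t_1$, equal to $1$ near $t=0$, gives a function $f_1$ which tends to $0$ in $C^\infty$ as $t_1\to0$. If $\Phi(v)=(-f_1,0)$, then $\uU+v$ is free near $t=0$.
\end{proof}

By continuous dependence, $U\leadsto_\theta U'\leadsto_{\theta'}U''$ implies $U\leadsto_{\theta+\theta'}U''$.

\begin{lemma}\label{lem:psi}
For all smooth states $(\eta,\psi)$, $(\eta,\psi')$ and all $\theta>0$ we have $(\eta,\psi)\leadsto_\theta(\eta,\psi')$.
\end{lemma}

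\begin{proof}
$\bullet$ \emph{Two opposite impulses.} Let $q\in C_c^\infty(\omega)$ be nonconstant. Add $\e^{-1}\Pi q$ to $\psi$, evolve freely for time $\e^2$, and subtract $\e^{-1}\Pi q$. The free arc is $(\eta^\e(t/\e),\e^{-1}\psi^\e(t/\e))$, where $(\eta^\e,\psi^\e)$ is the free solution with gravity $\e^2g$ and datum $(\eta,\Pi q+\e\psi)$. By Lemma \ref{lem:free} with zero gravity, these solutions exist on a fixed interval and are bounded in every $|\ |_s$ as $\e\to0$. By Taylor's formula,
\[
\eta^\e(\e)=\eta+O(\e),\qquad\psi^\e(\e)=\Pi q+\e\psi+\e\,\Pi Q(\eta,q)+O(\e^2).
\]
Letting $\e\to0$ and adding one more impulse, we get
\begin{equation}\label{kick}
(\eta,\psi)\leadsto_\theta\big(\eta,\ \psi+\Pi(Q(\eta,q)+q')\big)\qquad\forall q,q'\in C_c^\infty(\omega).
\end{equation}

$\bullet$ \emph{Density.} Take balls $\omega_0\Subset\omega_1\Subset\omega$, let $\mc O=\T^d\setminus\overline{\omega_1}$, and let $n>d/2$ be an integer. We claim that the restrictions to $\mc O$ of the functions $G(\eta)q$, $q\in C_c^\infty(\omega_0)$, are dense in $H^n(\mc O)$. A functional annihilating them is a distribution $f$ supported in $\overline{\mc O}$ such that, by symmetry, $G(\eta)f=0$ on $\omega_0$. The harmonic extension of $f$ to the fluid is smooth up to the part of the surface above $\omega_0$, and has zero Cauchy data there. Continued by zero across that part, it remains harmonic. By analyticity it vanishes, so $f=0$.

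Choose a constant $c$ such that $k:=\psi'-\psi+c>0$. By the claim there are $q_i\in C_c^\infty(\omega_0)$ with $G(\eta)q_i\to J\sqrt{2k}$ in $H^n(\mc O)$. On $\mc O$ we have $\nabla q_i=0$, hence
\[
Q(\eta,q_i)=\frac{(G(\eta)q_i)^2}{2J^2}\to k\quad\text{in }H^n(\mc O).
\]
Let $\chi_1\in C_c^\infty(\omega)$ equal $1$ near $\overline{\omega_1}$, and put $q_i'=\chi_1(k-Q(\eta,q_i))$. Then $Q(\eta,q_i)+q'_i\to k$ in $H^n(\T^d)$. Since $n$ is arbitrary, the lemma follows from \eqref{kick}.
\end{proof}

It remains to flatten the surface. We do so by many short free arcs, choosing $\psi$ anew at the start of each. These choices must not amplify short waves.

\begin{lemma}\label{lem:eta}
Let $\eta_0>-h$ be smooth with zero mean, and let $\theta>0$. For all large $n$ there are smooth free solutions $(\eta^j,\psi^j)$, $0\le j<n$, on $[0,\kappa]$, $\kappa=\theta/n$, such that
\[
\eta^0(0)=\eta_0,\qquad\eta^j(0)=\eta^{j-1}(\kappa)\quad(1\le j<n),
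\]
and $\eta^{n-1}(\kappa)\to0$ in $C^\infty$ as $n\to\infty$.
\end{lemma}

\begin{proof}
$\bullet$ \emph{Approximate arcs.} Let $\eta_*(t_0)=(1-t_0/\theta)\eta_0$ and $\psi_*=G(\eta_*)^{-1}\dot\eta_*$, for $t_0\in[0,\theta]$. The free solution issued from $(\eta_*(t_0),\psi)$ has a formal Taylor series in $t$, whose first component is $\eta_*(t_0)+tG(\eta_*(t_0))\psi+O(t^2)$. We ask that at $t=\kappa$ this component be $\eta_*(t_0)-\kappa\eta_0/\theta$. As $G(\eta_*)$ is invertible, this determines $\psi=\psi_*(t_0)+O(\kappa)$ as a formal series in $\kappa$, with coefficients smooth in $(t_0,x)$.

Apply Borel's lemma in $(t,\kappa)$ and take $t_0=j\kappa$. We obtain paths $\bar U^j$ on $[0,\kappa]$, bounded in every $|\ |_s$ uniformly in $j,n$. Up to errors $O(\kappa^\infty)$ in every norm, they are free, satisfy the matching conditions, and end with a flat surface. The Taylor coefficient of $\bar U^j$ is $a_*(j\kappa)+O(\kappa)$, where $a_*(t_0)>0$ is the Taylor coefficient of the free solution through $(\eta_*,\psi_*)(t_0)$.

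$\bullet$ \emph{Correction.} For $v=(v^j)_{0\le j<n}$ put $\uU^j=(\eta^j,\psi^j)=\bar U^j+v^j$ and
\[
\Phi(v)=\big(\pa_t\uU^j-F(\uU^j),\ \eta^j(0)-\eta^{j-1}(\kappa)\big)_{0\le j<n},\qquad\eta^{-1}(\kappa):=\eta_0,
\]
with the same norms on the components as in Section \ref{sec:proof}. Suppose that $|v^j|_{2\mu}\le\kappa$ for all $j$. Then \eqref{K} holds uniformly, and the Taylor coefficients satisfy $a^j(0)-a^{j-1}(\kappa)=O(\kappa)$ in $W^{1,\infty}$.

To solve $\Phi'(v)W=(\tilde f^j,y^j)_j$, we solve \eqref{lin} on the successive arcs, with source $\mc M\tilde f^j$ and initial value
\[
Z^j(0)=\big(\zeta^{j-1}(\kappa)+y^j,\ 0\big),\qquad\zeta^{-1}(\kappa):=0.
\]
Resetting the good unknown $\ph$ to zero can only decrease the energy \eqref{energy}. Therefore
\[
\mc E_s^j(0)\le(1+C_s\kappa)\,\mc E^{j-1}_s(\kappa)+C_s\|y^j\|_s .
\]
We combine this with \eqref{dE}. The total amplification is at most $(1+C_s\kappa)^ne^{C_s\theta}\le e^{2C_s\theta}$. Arguing first for $s=\sigma$, then for all $s$, and using \eqref{time}, we obtain \eqref{NM2} with $\Lambda(\ell)=C_\ell\,n$. Estimate \eqref{NM1} follows from (G1). Since $\Phi(0)=O(n^{-\infty})$ in every norm, for large $n$ Theorem \ref{NM} gives $v$ with $\Phi(v)=0$, and $v=O(n^{-\infty})$ in every norm.
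\end{proof}

\noindent
\textbf{Proof of Proposition \ref{prop:approx}.}
Follow the arcs of Lemma \ref{lem:eta}. Before each arc, adjust $\psi$ by Lemma \ref{lem:psi} in time $\theta/n$; after the last one, set $\psi$ to zero in the same way. By transitivity $U\leadsto_{3\theta}(\eta^{n-1}(\kappa),0)$. Letting $n\to\infty$ gives $U\leadsto_{3\theta}0$, and $\theta$ is arbitrary. \qed

\bigskip\noindent
\textbf{Proof of Theorem \ref{thm:2}.}
Let $\delta$ be as in Theorem \ref{thm:1}. After a short free arc, Proposition \ref{prop:approx} brings $U_{in}$ to a smooth state $U'$ with $\|U'\|_{s_*+1/2}\le\delta/2$, in total time less than $(T-T_*)/2$. The system, impulses included, is invariant under $(t,\eta,\psi,P)\mapsto(-t,\eta,-\psi,P)$. So $U_{end}$ is reached in the same way, in time less than $(T-T_*)/2$, from a smooth state $U''$ with $\|U''\|_{s_*+1/2}\le\delta/2$. Theorem \ref{thm:1} joins $U'$ to $U''$ in the remaining time, with solution and pressure smooth in $x$. The Taylor coefficient is positive on each piece, and the uniqueness argument of Section \ref{sec:proof} applies piece by piece. \qed

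\begin{remark}
The impulses cannot be dispensed with in Theorem \ref{thm:2}. Along a solution without impulses satisfying the Taylor sign condition, \eqref{taylor} gives $(\pa_t+V\cdot\nabla)B\ge-g$: surface particles do not accelerate downward faster than in free fall. Starting from rest, one can then reach in time $T$ only states with $B\ge-gT$. So no single time works for all targets. We do not know whether all smooth states can be joined by such solutions in a time depending on the states.
\end{remark}

\end{document}
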